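\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{defi}[theor]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Hel}{\mathcal{H}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tmix}{t_{mix}}
\newcommand{\trel}{t_{rel}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\In}{{\rm In}}
\newcommand{\hex}{{\rm hex}}

\title[Log-Sobolev inequalities and cutoff for the switch chain]{Sharp log-Sobolev inequalities, and cutoff for the switch chain on regular graphs of every degree}
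\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the switch chain on simple $d$--regular graphs of size $n$, bipartite or not, in the entire range $1\leq d\leq n/2$. We show that, up to universal constant factors, its Modified log-Sobolev Inequality (MLSI) constant and relaxation time are $nd$, its log-Sobolev constant is $nd\log(n/d)$, and its mixing time is $nd\log n$. We also prove that the chain exhibits total variation cutoff, however $d$ depends on $n$. The order of the MLSI constant and of the mixing time was previously known for fixed $d$ only. For arbitrary degree sequences with $m$ edges and maximum degree at most $c\sqrt m$, we obtain the optimal orders $m$ and $m\log m$ for these two quantities.
\end{abstract}

\maketitle

\section{Introduction}

Consider an irreducible Markov generator $Q$ on a finite set $\Omega$, reversible with respect to a probability measure $\pi$, and write $\Dir(f,g)=-\E_\pi[fQg]$. The {\it relaxation time} $\trel(Q)$, the {\it MLSI constant} $\alpha_{MLSI}(Q)$ and the {\it log-Sobolev (LSI) constant} $\alpha_{LSI}(Q)$ are the smallest numbers for which
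$$
\Var_\pi f\leq \trel\,\Dir(f,f),\qquad \Ent_\pi f\leq\alpha_{MLSI}\,\Dir(f,\log f),\qquad \Ent_\pi f\leq \alpha_{LSI}\,\Dir(\sqrt f,\sqrt f)
$$
hold for all $f:\Omega\to(0,\infty)$. Here $\Ent_\pi f=\E_\pi[f\log(f/\E_\pi f)]$. One has $\trel/2\leq\alpha_{MLSI}\leq\alpha_{LSI}/4$. Relative entropy with respect to $\pi$ decays along the chain at least as fast as $\exp(-t/\alpha_{MLSI})$, so that the worst-case total variation mixing time satisfies
\begin{equation}\label{eq:mix}
\tmix(Q,\varepsilon)\leq\alpha_{MLSI}(Q)\Big(\log\log\frac1{\min\pi}+\log\frac1{2\varepsilon^2}\Big);
\end{equation}
see \cite{BT}. A sequence of chains has {\it cutoff} if $\tmix(Q,\varepsilon)/\tmix(Q,1/4)\to1$ for every $\varepsilon\in(0,1)$.

This paper concerns the following chain. Let $K$ be a complete bipartite graph or a complete graph on a vertex set $V$, and put $\kappa=1$ in the first case and $\kappa=2$ in the second. We identify graphs with their edge sets. Given positive integers $(d_v)_{v\in V}$, let $\Omega$ be the set of subgraphs of $K$ with these degrees, assumed non-empty, and let $\pi$ be the uniform measure on $\Omega$. Set
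$$
m:=\frac12\sum_{v\in V}d_v,\qquad \Lambda:=\max_{uv\in K}d_ud_v .
$$
A {\it switching} of $G\in\Omega$ is a $4$--cycle $s$ of $K$ whose edges lie alternately inside and outside $G$. We write $\Sw(G)$ for the set of switchings of $G$, and $G^s:=G\triangle s$. The {\it switch chain} has the generator
$$
Q:=\frac{L}{\kappa\binom m2},\qquad\mbox{where}\quad Lg(G):=\sum_{s\in\Sw(G)}\big(g(G^s)-g(G)\big).
$$
It is classical that the chain is irreducible for every degree sequence. By the {\it regular case} we mean that $K=K_{n,n}$ or $K=K_n$ with $n\geq4$, and that all degrees equal $d$, where $1\leq d\leq n/2$. Then $m=nd/\kappa$ and $\Lambda=d^2\leq m$. Larger degrees reduce to these by complementation, which preserves $L$.

Polynomial mixing was proved for regular bipartite graphs in \cite{KTV}, for regular graphs in \cite{CDG}, and for maximum degree $\Delta\leq c\sqrt m$ in \cite{GS}. It has now been obtained for all bipartite degree sequences by Fu, Qin and Wang \cite{FQW}, and announced for all graphical sequences in \cite{OAI}. Estimates of the correct order are much scarcer. For regular bipartite graphs, Tikhomirov and Youssef \cite{TY1} showed that $\trel=O(nd)$ when $3\leq d\leq n^c$, and that $\alpha_{LSI}=O_d(n\log n)$ for fixed $d$. In \cite{TY2} they introduced a regularized MLSI and used it to prove $\alpha_{MLSI}=O_d(n)$, and hence $\tmix=O_d(n\log n)$, again for fixed $d$. Their regularization principle was later sharpened in \cite{STY,SY}. For $K$ complete, Robertson \cite{Rob} recently proved that $\trel=O(m)$ and $\tmix=O(\Delta^2m\log m)$ whenever $m\geq C\Delta^8$. This settles the fixed-degree conjecture of \cite{CDG}, and covers regular graphs with $d\leq cn^{1/7}$ with a loss of $d^2$ in the mixing time.

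Our first result removes the restriction on $d$ in \cite[Theorem~1.3]{TY2} and gives the optimal dependence on $d$. The symbol $\asymp$ denotes equality up to universal constant factors.

\begin{theor}\label{th:regular}
In the regular case, for all $1\leq d\leq n/2$,
$$
\trel(Q)\asymp\alpha_{MLSI}(Q)\asymp nd,\qquad \alpha_{LSI}(Q)\asymp nd\log\frac nd,\qquad \tmix(Q,1/4)\asymp nd\log n .
$$
\end{theor}

Away from the dense regime, regularity is not needed. Note that $\Lambda\leq\Delta^2$.

\begin{theor}\label{th:general}
There is a universal constant $c_0>0$ such that for every degree sequence with $\Lambda\leq c_0m$,
$$
\trel(Q)\asymp\alpha_{MLSI}(Q)\asymp m,\qquad \tmix(Q,1/4)\asymp m\log m .
$$
\end{theor}

Cutoff is known for the analogous dynamics on the configuration model, and for the macroscopic projection of a type-constrained variant; see \cite{KBM} and the references there. For simple graphs we prove the following.

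\begin{theor}\label{th:cutoff}
The switch chain has cutoff along every sequence of regular cases with $n\to\infty$, and along every sequence of degree sequences with $\Lambda=o(m)$.
\end{theor}

The proof does not identify the constant in the cutoff time. We can do so for bipartite graphs with $\Lambda=m^{o(1)}$, where Proposition~\ref{prop:location} gives $\tmix=(\frac12+o(1))m\log m$. For degrees growing polynomially in $n$, the constant is left open. We work in continuous time, as in \cite{TY2}; see \cite{CSC} for the passage to lazy chains.

The functional inequalities are not proved by comparison with the configuration model. We expose the graph gradually and bound each increment of entropy, following the martingale method of \cite{LuY,LY}, which was applied to random transpositions in \cite{GQ,Goel}. In the sparse regime we expose edges. This amounts to working in the links of the simplicial complex whose spectral properties are studied in \cite{Rob}. The main point is a recursion which shows that the effect of blocked switchings decays geometrically. In the dense regime we expose vertices, and we absorb the error made at one vertex into the entropy carried by three vertices.

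For cutoff we use the varentropy method of Salez \cite{Sal}, in the form given by Pedrotti and Salez \cite{PS} for non-negatively curved chains (see \cite{Ped} for another extension beyond non-negative curvature). What is new is the curvature estimate: the Bakry--\'Emery curvature of $L$ is at least $-C\Lambda$ everywhere, and at least $-o(n^2)$ at dense quasirandom graphs.

Sections~\ref{sec:sparse} and~\ref{sec:dense} contain the entropy inequalities in the sparse and dense regimes. Curvature is treated in Section~\ref{sec:curv}, and the three theorems are deduced in Section~\ref{sec:mixing}.

\section{MLSI and edge exposure}\label{sec:sparse}

\subsection{Preliminaries}
The letters $C,c$ denote positive constants which may change from line to line. Unless stated otherwise they are universal. We write $N(v)$ for the neighborhood of $v$ in $G$, and $N[v]=N(v)\cup\{v\}$. We will often use that $|\Sw(G)|\leq m^2$, and that at most $\sum_{x\in N(v)}d_x\leq\Lambda$ edges of $G$ meet $N[v]$. Put
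$$
\Phi(x,y):=(x-y)\log\frac xy,\qquad \Psi(x,y):=x\log\frac xy-x+y,\qquad \nabla_sg:=g(G^s)-g(G),
$$
$$
\Gamma(g):=\frac12\sum_{s\in\Sw(G)}(\nabla_sg)^2,\qquad \D(f):=\E\,\Gamma(\sqrt f),\qquad \I(f):=\frac12\E\sum_{s\in\Sw(G)}\Phi\big(f(G),f(G^s)\big).
$$
Thus $\D$ and $\I$ are the LSI and MLSI Dirichlet forms of $L$, and $4\D\leq\I$. We have $\Ent f=\min_{t>0}\E\Psi(f,t)$ and
\begin{equation}\label{eq:psi}
(\sqrt x-\sqrt y)^2\leq\Psi(x,y)\leq C\big(1+\log_+(x/y)\big)(\sqrt x-\sqrt y)^2 .
\end{equation}
The next observation allows us to discard atypical stages of an exposure.

\begin{lemma}\label{lem:rare}
Let $G\sim\pi$, let $\mathcal F$ be a $\sigma$--field on the same probability space, and let $\B\in\mathcal F$ satisfy $\Prob(\B\mid G)\leq\beta$. Then $\E[\one_\B\,\Ent(f(G)\mid\mathcal F)]\leq\beta\,\Ent f$.
\end{lemma}
\begin{proof}
The left side is at most $\E[\one_\B\Psi(f(G),\E f)]$, and $\Psi\geq0$.
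\end{proof}

The rest of the section is devoted to the following statement.

\begin{prop}\label{prop:sparse}
There are $c_0,C>0$ such that if $\Lambda\leq c_0m$, then $\Ent f\leq Cm^{-1}\I(f)$ for all $f>0$. In the regular case the same assumption also gives $\Ent f\leq Cm^{-1}\log(n/d)\,\D(f)$.
\end{prop}

\subsection{Thin sets and edge probabilities}
For $F\subset K$ let $\Omega_F:=\{G\in\Omega:G\supset F\}$. We consider only sets $F$ with $\Omega_F\neq\emptyset$. The symbols $\pi_F,\E_F,\Ent_F,\Cov_F$ refer to the uniform measure on $\Omega_F$. The forms $\D_F,\I_F$ are defined with this measure and with the switchings disjoint from $F$. Write
$$
k_F:=m-|F|,\qquad r_u:=d_u-\deg_F(u),\qquad \pi_F(e):=\pi_F(e\in G).
$$
Let $\delta\leq1/48$ be a universal constant, to be fixed in the proof of Lemma~\ref{lem:hell}. The constants $C$ preceding that choice do not depend on $\delta$.

\begin{defi}
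A set $F$ with $k_F\geq12$ is thin if $r_ur_v\leq\delta k_F$ for all $uv\in K$, and $r_u+\sum_{x:\,ux\in F}r_x\leq\delta k_F$ whenever $r_u>0$.
\end{defi}

Fix a thin set $F_0$. Let $k:=k_{F_0}$, and let $r^0$ be its vector of residual degrees. The matrices below are indexed by the vertices with $r^0_u>0$. For $F\supset F_0$ and $G\in\Omega_F$, let $X$ be the adjacency matrix of $G\setminus F$. Let $W$ be the adjacency matrix of $G$, with ones added on the diagonal if $\kappa=2$. The matrix $Z:=W-X$ is constant on $\Omega_F$. Thinness gives, entrywise,
\begin{equation}\label{eq:Wr}
Wr\leq Wr^0\leq2\delta k .
\end{equation}
For $uv\in K\setminus F$, the numbers of switchings disjoint from $F$ which remove and create $uv$ are, respectively,
\begin{equation}\label{eq:outin}
\begin{split}
\Out&=X_{uv}\big(\kappa k_F-(Wr)_u-(Wr)_v+(WXW)_{uv}\big),\\
\In&=(1-X_{uv})\big(r_ur_v-(XWX)_{uv}\big).
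\end{split}
\end{equation}
Indeed, for the first we choose an oriented edge $xy\in G\setminus F$ with $W_{ux}=W_{vy}=0$ (and with $x$ on the side of $v$ if $\kappa=1$). For the second we choose $ux,yv\in G\setminus F$ with $W_{xy}=0$. Since a switching is an involution, for every function $g$ we have
\begin{equation}\label{eq:flux}
\E_F[g\,\Out]=\E_F\sum_sg(G),\qquad \E_F[g\,\In]=\E_F\sum_sg(G^s),
\end{equation}
where $s$ runs over the switchings counted by $\Out$. In particular $\E_F\Out=\E_F\In$. The next lemma is a switching estimate in the style of \cite{McK}.

\begin{lemma}\label{lem:marg}
If $F\supset F_0$, $k_F\geq k/2$ and $uv\in K\setminus F$, then
$$
\frac k4X_{uv}\leq\Out\leq2kX_{uv},\qquad \frac{r_ur_v}{4k}\leq\pi_F(uv)\leq\frac{4r_ur_v}{k}.
$$
\end{lemma}
\begin{proof}
The bounds on $\Out$ follow from \eqref{eq:Wr}, and they hold already for $k_F\geq k/3$. Since $\In\leq r_ur_v$, so does the upper bound on $\pi_F(uv)$.

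If $x\neq v$ and $y\neq u$, conditioning on $X_{ux}W_{xy}=1$ adds at most two edges to $F$, and neither of them is $yv$. The conditional mean of $X_{yv}$ is therefore at most $4r_yr_v/k$. Hence
$$
\E_F\big[(1-X_{uv})(XWX)_{uv}\big]\leq\frac{4r_v}k\,\E_F(XWr)_u\leq8\delta r_ur_v .
$$
As $\E_FX_{uv}\leq4\delta$, we obtain $2k\pi_F(uv)\geq\E_F\In\geq(1-12\delta)r_ur_v\geq r_ur_v/2$.
\end{proof}

\subsection{The one-edge estimate}
Fix $f>0$, and define
$$
a_F:=\sqrt{\E_Ff},\qquad Y(F,u):=\E_F\sum_vX_{uv}\,(a_{F+uv}-a_F)^2 .
$$
Given a sequence of vertices $(x_0,x_1,\dots)$, we denote by $F_{(j)}$ the union of $F$ and the non-loop pairs among $x_0x_1,\dots,x_{j-1}x_j$.

\begin{lemma}\label{lem:rec}
If $F\supset F_0$ and $k_F\geq k/2$, then for every $u$,
\begin{align*}
Y(F,u)\leq\frac Ck\,\E_F\Big[&\sum_{s}(\nabla_s\sqrt f)^2+4\delta k\,Y(F,u)+\sum_{x_0,x_1}X_{x_0x_1}\frac{\delta k}{r^0_{x_1}}\,Y(F_{(1)},x_1)\\
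&+\sum_{x_0,x_1,x_2}X_{x_0x_1}W_{x_1x_2}\,Y(F_{(2)},x_2)\Big].
\end{align*}
Here $s$ runs over the switchings through $u$ which are disjoint from $F$, and the other two sums are restricted to $u\in\{x_0,x_1\}$.
\end{lemma}
\begin{proof}
For a function $T\geq0$ on $\Omega_F$, set
$$
\Hel(T):=\big(\sqrt{\E_F[fT]}-a_F\sqrt{\E_FT}\big)^2,\qquad M(T):=\E_F[(f+a_F^2)T].
$$
The functional $\Hel$ is convex and homogeneous, hence subadditive, and
\begin{equation}\label{eq:cov}
\Hel(T)M(T)\leq\Cov_F(f,T)^2\leq2\,\Hel(T)M(T).
\end{equation}
Also $Y(F,u)=\sum_v\Hel(X_{uv})$. Fix $uv\in K\setminus F$. Since $WXW-XWX=ZXW+XXZ-XZX$, formulas \eqref{eq:outin} give
\begin{equation}\label{eq:six}
\Out-\In=(\kappa k_F+r_ur_v)X_{uv}-r_ur_v-T_1-T_2+T_3+T_4+T_5-T_6,
\end{equation}
where
\begin{align*}
T_1&=X_{uv}(Wr)_u,&T_2&=X_{uv}(Wr)_v,&T_3&=(XWX)_{uv},\\
T_4&=X_{uv}(ZXW)_{uv},&T_5&=X_{uv}(XXZ)_{uv},&T_6&=X_{uv}(XZX)_{uv}.
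\end{align*}
By thinness and \eqref{eq:Wr}, $T_i\leq2\delta kX_{uv}$ for $i\neq3$. By Lemma~\ref{lem:marg}, both $T_3$ and $\In$ are at most $r_ur_v\leq4k\pi_F(uv)$. Thus $M(T)\leq CkM(X_{uv})$ when $T$ is $\Out$, $\In$, or any $T_i$.

Let $D_{uv}:=\E_F\sum_s(\nabla_s\sqrt f)^2$, the sum being over the switchings counted by $\Out$. By \eqref{eq:flux} and the Cauchy--Schwarz inequality,
$$
\Cov_F(f,\Out-\In)^2\leq2D_{uv}\,\E_F[f(\Out+\In)]\leq CkM(X_{uv})D_{uv}.
$$
Taking the covariance of \eqref{eq:six} with $f$ and using \eqref{eq:cov}, we get
\begin{equation}\label{eq:HX}
\Hel(X_{uv})\leq\frac Ck\Big(D_{uv}+\sum_{i=1}^6\Hel(T_i)\Big).
\end{equation}

For $\omega=(x_0,x_1,x_2,x_3)$, let $I_\omega:=X_{x_0x_1}W_{x_1x_2}X_{x_2x_3}$. Each $T_i$ is the sum of $I_\omega$ over a deterministic set of sequences. For $i=1,\dots,6$ these sequences have the respective forms
$$
(v,u,x,y),\quad(u,v,y,x),\quad(u,x,y,v),\quad(u,v,y,x),\quad(v,u,x,y),\quad(x,u,v,y).
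$$
For $i\geq4$ the set is further restricted by conditions on the constant matrix $Z$. In every case $u\in\{x_0,x_1\}$, and $\omega$ determines $v$. The event $\{I_\omega=1\}$ is either empty or equal to $\Omega_{F_{(3)}}$. By subadditivity,
$$
\sum_v\sum_{i=1}^6\Hel(T_i)\leq6\,\E_F\sum_{\omega:\,u\in\{x_0,x_1\}}I_\omega(a_{F_{(3)}}-a_F)^2\leq18\sum_{j=1}^3\E_F\sum_{\omega:\,u\in\{x_0,x_1\}}I_\omega(a_{F_{(j)}}-a_{F_{(j-1)}})^2 .
$$
The $j$--th difference vanishes unless $x_{j-1}x_j\in G\setminus F_{(j-1)}$. For $j=1$, the pair $(x_0,x_1)$ has $(Wr)_{x_1}\leq2\delta k$ completions. For $j=2$, the triple $(x_0,x_1,x_2)$ has $r_{x_2}\leq\delta k/r^0_{x_1}$ completions. Summing over $x_j$ and conditioning on $\Omega_{F_{(j-1)}}$, we bound the three expectations by the last three terms in the statement. It remains to sum \eqref{eq:HX} over $v$.
\end{proof}

\begin{lemma}\label{lem:hell}
For a suitable universal choice of $\delta$,
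$$
\sum_uY(F_0,u)\leq\frac Ck\D_{F_0}(f)+Ck2^{-k/4}\,\Ent_{F_0}f .
$$
\end{lemma}
\begin{proof}
Call a non-negative function $w(F,u)$, defined for $F\supset F_0$, a {\it load}. Set
$$
\|w\|:=\max_{G\in\Omega_{F_0},\,u}\ \sum_{F\subset G}w(F,u),\qquad \mathcal Y(w):=\E_{F_0}\sum_{F\subset G}\sum_uw(F,u)Y(F,u).
$$
Suppose that $w$ is supported on sets with $k_F\geq k/2$, and apply Lemma~\ref{lem:rec} to each term. Since a switching has four vertices, we get
$$
\mathcal Y(w)\leq\frac Ck\|w\|\,\D_{F_0}(f)+\mathcal Y(w').
$$
Here $w'$ collects the coefficients of $Y(F,u)$, $Y(F_{(1)},x_1)$ and $Y(F_{(2)},x_2)$, so the sets in its support have at most two more edges than those in the support of $w$.

To estimate $\|w'\|$, fix $G$ and a vertex $z$. There are at most $r^0_z$ relevant pairs $(x_0,x_1)$ with $x_1=z$, and at most $(Wr^0)_z$ relevant triples $(x_0,x_1,x_2)$ with $x_2=z$. Each of them arises from two values of $u$. Therefore
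$$
\sum_{F'\subset G}w'(F',z)\leq\frac Ck\Big(4\delta k+2r^0_z\,\frac{\delta k}{r_z^0}+2(Wr^0)_z\Big)\|w\|\leq10C\delta\|w\|.
$$
We fix $\delta$ so that $\|w'\|\leq\|w\|/2$.

Further, $(a_F-a_{F_0})^2\leq\E_F(\sqrt f-a_{F_0})^2$ for every $F$, by the triangle inequality in $L^2(\pi_F)$. This gives $Y(F,u)\leq4r_u^0\,\E_F(\sqrt f-a_{F_0})^2$. By \eqref{eq:psi}, every load thus satisfies $\mathcal Y(w)\leq8k\|w\|\,\Ent_{F_0}f$. Start from $w(F,u)=\one_{\{F=F_0\}}$, iterate $\lfloor k/4\rfloor$ times, and apply the last bound to the final load.
\end{proof}

For a set $F$ with $k=k_F$, the entropy carried by one further random edge is
$$
J(F):=\frac1k\sum_{e\in K\setminus F}\pi_F(e)\,\Psi(a_{F+e}^2,a_F^2)\leq\Ent_Ff .
$$
Let $r_{\min}$ be the smallest positive residual degree, and put $\ell(F):=\log(4k/r_{\min}^2)$.

\begin{lemma}\label{lem:edge}
If $F$ is thin and $k=k_F$, then
$$
J(F)\leq\frac C{k^2}\min\big(\I_F(f),\,\ell(F)\D_F(f)\big)+C2^{-k/5}\,\Ent_Ff .
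$$
\end{lemma}
\begin{proof}
Let $\rho_e:=a_{F+e}^2/a_F^2$. By Lemma~\ref{lem:marg}, $\rho_e\leq1/\pi_F(e)\leq4k/r_{\min}^2$. The bound with $\D_F$ thus follows from \eqref{eq:psi} and Lemma~\ref{lem:hell}.

For the bound with $\I_F$, the same two facts handle the edges with $\rho_e\leq256$. If $\rho_e>256$, Lemma~\ref{lem:marg} gives
$$
\E_F[f\,\Out]\geq\tfrac k4\pi_F(e)a_{F+e}^2,\qquad \E_F[f\,\In]\leq4k\pi_F(e)a_F^2 ,
$$
and the ratio of the two expectations is at least $\rho_e/16\geq\sqrt{\rho_e}$. By \eqref{eq:flux} and convexity of $\Phi$,
$$
\frac k{16}\pi_F(e)\,a_{F+e}^2\log\rho_e\leq\Phi\big(\E_F[f\,\Out],\E_F[f\,\In]\big)\leq\E_F\sum_s\Phi\big(f(G),f(G^s)\big),
$$
where $s$ runs over the switchings counted by $\Out$. Summed over $e$, the right side is at most $4\I_F(f)$. Finally, $\Psi(a_{F+e}^2,a_F^2)\leq a_{F+e}^2\log\rho_e$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sparse}}
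We will choose a large constant $k_0$, and then a small $c_0\leq\min(\delta/30,1/k_0)$. Note that $m\geq1/c_0\geq k_0$. Order the edges of $G\sim\pi$ uniformly at random. Let $R_k$ consist of the last $k$ edges, and put $F_k:=G\setminus R_k$. Given $F_k$, the graph $G$ is uniform on $\Omega_{F_k}$. With $h_k:=\E\,\Ent_{F_k}f$, the chain rule gives
$$
h_m=\Ent f,\qquad h_k-h_{k-1}=\E J(F_k).
$$

We claim that for $k\geq k_0$,
\begin{equation}\label{eq:thinprob}
\Prob(F_k\mbox{ is not thin}\mid G)\leq Ck\exp(-ck^{1/3}).
\end{equation}
We use the bound $\Prob(|R_k\cap A|\geq t\mid G)\leq(e|A|k/(mt))^t$, valid for $A\subset G$ and integers $t\geq1$. It shows that $r_u\geq\max(k^{1/3},6kd_u/m)$ has probability at most $2e(kd_u/m)2^{-k^{1/3}}$. These probabilities sum to at most $4ek2^{-k^{1/3}}$. If none of these events occurs, then $r_u\leq d_u$ gives $r_ur_v\leq\max(k^{2/3},6k\Lambda/m)\leq\delta k$ for all $uv\in K$.

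If the second condition of thinness fails at $u$, then $R_k$ contains an edge at $u$, and at least $\delta k/4$ further edges among the at most $\Lambda$ edges meeting $N[u]$. For a specified edge at $u$, this has probability at most $(k/m)2^{-\delta k/4}$. Summing over the $2m$ incidences proves \eqref{eq:thinprob}.

Given $G$, a switching is disjoint from $F_k$ with probability $k(k-1)/(m(m-1))\leq k^2/m^2$. Lemmas~\ref{lem:rare} and~\ref{lem:edge} now give, for $k_0$ large enough,
\begin{equation}\label{eq:sum}
\Ent f-h_{k_0}\leq\sum_{k>k_0}\frac C{k^2}\,\frac{k^2}{m^2}\,\I(f)+\frac14\Ent f\leq\frac Cm\I(f)+\frac14\Ent f .
\end{equation}
Given $G$, the set $R_{k_0}$ is an induced matching of $G$ with probability at least $1-2k_0^2c_0$, which exceeds $3/4$ for small $c_0$. This event is determined by $F_{k_0}$. On it, $\Omega_{F_{k_0}}$ is a copy of the set of all perfect matchings of $K_{k_0,k_0}$ or $K_{2k_0}$, on which the switch chain satisfies an LSI with a constant depending only on $k_0$. Thus $h_{k_0}\leq Cm^{-2}\D(f)+\frac14\Ent f$, and the first assertion follows.

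For the second assertion we use the other bound of Lemma~\ref{lem:edge}. The first term on the right of \eqref{eq:sum} becomes $Cm^{-2}\D(f)\sum_k\ell_k$, where $\ell_k$ is the maximum over $G$ and $s\in\Sw(G)$ of $\E[\ell(F_k)_+\mid G,\ s\cap F_k=\emptyset]$. We need $\sum_k\ell_k\leq Cm\log(n/d)$. The trivial bound $\ell_k\leq\log(4m)$ suffices if $d\leq\sqrt n$, and it always suffices for the terms with $k\leq m/\log n$.

Let $d>\sqrt n$ and $k>m/\log n$, and note that $n\geq1/c_0$ is large. The Chernoff bound for hypergeometric variables gives $r_{\min}\geq dk/(2m)$ with conditional probability at least $1-1/n$. Hence $\ell_k\leq\log(16n/d)+\log(m/k)+C$, and summing over $k$ finishes the proof. \qed

\section{LSI and vertex exposure}\label{sec:dense}

Throughout this section we are in the regular case with $p:=d/n\in[p_0,1/2]$ and $q:=1-p$. Constants may depend on $p_0>0$.

\begin{prop}\label{prop:dense}
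For all $f>0$ we have $\Ent f\leq Cn^{-2}\,\D(f)$.
\end{prop}

\subsection{The neighborhood of a vertex}
We use two enumeration theorems. Both hold for a sufficiently small fixed $\sigma>0$, which we take to be at most $1/20$, when the density $\beta$ is bounded away from $0$ and $1$.

By McKay and Wormald \cite{MW}, if integers $t_1,\dots,t_N$ have an even sum and mean $\bar t=\beta(N-1)$, and $\max|t_i-\bar t|=O(N^{1/2+\sigma})$, then the number of graphs with these degrees is
$$
(\sqrt2+o(1))\big(\beta^\beta(1-\beta)^{1-\beta}\big)^{\binom N2}\prod_i\binom{N-1}{t_i}\exp\Big(\frac14-\frac{\big(\sum_i(t_i-\bar t)^2\big)^2}{4\beta^2(1-\beta)^2(N-1)^4}\Big).
$$
By Canfield, Greenhill and McKay \cite[Theorem~1]{CGM}, suppose that $N\asymp N'$, that $s_1,\dots,s_{N'}$ have mean $\bar s=\beta N$, that $t_1,\dots,t_N$ have mean $\bar t=\beta N'$, and that all deviations from the means are $O(N^{1/2+\sigma})$. Then the number of bipartite graphs with these degrees is
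$$
\binom{NN'}{\beta NN'}^{-1}\prod_i\binom N{s_i}\prod_i\binom{N'}{t_i}\exp\Big(-\frac12\Big(1-\frac{\sum(s_i-\bar s)^2}{\beta(1-\beta)NN'}\Big)\Big(1-\frac{\sum(t_i-\bar t)^2}{\beta(1-\beta)NN'}\Big)+o(1)\Big).
$$

Put $\theta:=d/|V|$. A degree sequence on $U\subset V$, $|U|=j$, is called {\it balanced} if all degrees are within $j^{1/2+\sigma}$ of $\theta j$ and, for $\kappa=1$, both sides of $U$ have size within $j^{1/2+\sigma}$ of $j/2$. Until the end of Subsection~\ref{sub:vertex}, $j$ is large, the probability space consists of the realizations in $K[U]$ of a balanced sequence $(d_a)_{a\in U}$ with the uniform measure, and $\D$ refers to this space.

\begin{lemma}\label{lem:row}
The law $\mu$ of $N(v)$ is pointwise within a factor $2$ of a probability measure $\mu'(S)\propto\prod_{a\in S}w_a$ on the $d_v$--subsets of $\{a\in U:va\in K\}$, where $1\leq w_a\leq1+j^{-1/3}$. Moreover, let $a\neq b$ satisfy $va,vb\in K$, and set $\xi:=|N(b)\setminus N[a]|$ and $\xi_0:=q\theta j$. Then
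$$
\Prob\big(|\xi-\xi_0|>t\ \big|\ N(v)\big)\leq Ce^{-ct^2/j},\qquad t\geq j^{3/4}.
$$
\end{lemma}
\begin{proof}
The probability $\mu(S)$ is proportional to the number of realizations of $(d_a-\one_S(a))_{a\neq v}$. In either formula above, $\beta$ does not depend on $S$, and the exponent varies with $S$ by $O(j^{-1/2+3\sigma})+o(1)$. The product of binomial coefficients is proportional to $\prod_{a\in S}w_a$, where the ratios of the weights are $1+O(j^{-1/2+\sigma})$. This proves the first claim.

Now condition on $N(v)$ and $N(a)$. The remaining degrees change by at most two, so the same argument applies to the neighborhood of $b$ in $U\setminus\{v,a\}$. Under the resulting measure $\mu'$, exchanging two candidate neighbors shows that their inclusion probabilities agree up to a factor $1+j^{-1/3}$. Thus $\xi$ has mean $\xi_0+O(j^{2/3})$. Independent Bernoulli variables conditioned on their sum are negatively associated \cite{JP}, so Hoeffding's inequality applies.
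\end{proof}

\begin{lemma}\label{lem:rowLSI}
For every positive function $g$ of $S=N(v)$,
$$
\Ent_\mu\,g\leq\frac Cj\,\E_\mu\sum_{a\in S,\ b\notin S}\big(\sqrt{g(S)}-\sqrt{g(S-a+b)}\big)^2,
$$
where $b$ runs over the vertices of $U$ with $vb\in K$.
\end{lemma}
\begin{proof}
By bounded perturbation, we may replace $\mu$ by $\mu'$. We use a thinning argument, as in the field dynamics of \cite{CFYZ}. Let $T$ retain each $a\in S$ independently with probability $1-1/w_a\leq1/2$. The joint law of $(S,T)$ is proportional to $\prod_{a\in T}(w_a-1)$. So given $T$, the set $S$ is uniform among the $d_v$--sets containing $T$.

The measure $\mu'$ is strongly log-concave, its generating polynomial being a rescaled elementary symmetric polynomial. By Cryan, Guo and Mousa \cite{CGMo}, passing to a uniformly random $i$--subset of $S$ therefore contracts relative entropy with respect to $\mu'$ by the factor $i/d_v$. Hence thinning with probability $1/2$ contracts it by $1/2$, and so does the further thinning $T$. By the chain rule, $\Ent\,g\leq2\,\E\,\Ent(g\mid T)$.

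By Lee and Yau \cite[Theorem~5]{LY}, the uniform measure on the $r$--subsets of an $N$--set satisfies the inequality of the lemma with $C/j$ replaced by $\frac CN\log\frac{N^2}{r(N-r)}$. In our situation $N-r\geq cj$ and $r=d_v-|T|$. Given $S$, the variable $r$ dominates a binomial variable with parameters $(d_v,1/2)$. The conditional mean of the Lee--Yau constant, taken to be zero when $r=0$, is thus at most $C/j$.
\end{proof}

\subsection{The one-vertex estimate}\label{sub:vertex}
For $T\subset U$, let $\Delta_T$ be the entropy of $\E[f\mid N(x),\,x\in T]$. Let $\bar\Delta_i$ be the average of $\Delta_T$ over all sets with $|T|=i$.

\begin{lemma}\label{lem:vertex}
For every small enough $\tau>0$ and every $j\geq j(\tau,p_0)$,
$$
\bar\Delta_1\leq\frac C{\tau j^3}\D(f)+C\tau\bar\Delta_3+e^{-j^{1/3}}\,\E f,
$$
where $C$ does not depend on $\tau$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:rowLSI} to $g(S)=\E_Sf$, where $\E_S$ denotes expectation given $N(v)=S$. Fix $a\in S$ and $b\notin S$, put $S':=S-a+b$, and let $\xi$ be as in Lemma~\ref{lem:row}. A graph with $N(v)=S$ has exactly $\xi$ switchings leading to $N(v)=S'$, namely the cycles $(v,a,x,b)$ with $x\in N(b)\setminus N[a]$. They do not change $\xi$. A graph with $N(v)=S'$ has exactly $|N(a)\setminus N[b]|=\xi+d_a-d_b$ switchings leading back.

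Give each pair of graphs related by such a switching the weight $\one_{\{\xi\geq\tau j\}}/\xi$, and normalize. This is a coupling of two measures whose densities with respect to $\E_S$ and $\E_{S'}$ are
$$
\rho\propto\one_{\{\xi\geq\tau j\}},\qquad \rho'\propto\one_{\{\xi\geq\tau j\}}\Big(1+\frac{d_a-d_b}\xi\Big).
$$
Let $\B:=\{|\xi-\xi_0|>j^{3/4}\}$ and $\B_0:=\{\xi<\tau j\}\subset\B$. Given $N(v)$, these events have probabilities at most $e^{-c\sqrt j}$ and $e^{-cj}$. Since $|d_a-d_b|\leq2j^{1/2+\sigma}$, the ratio $(d_a-d_b)/\xi$ varies by $O(j^{-2/3})$ outside $\B$, and is $O(j^{-5/12})$ outside $\B_0$. Consequently, $\rho,\rho'\leq2$ and
\begin{equation}\label{eq:rho}
(\rho-1)^2,\ (\rho'-1)^2\leq Cj^{-4/3}+Cj^{-5/6}\one_\B+\one_{\B_0}.
\end{equation}
By the triangle inequality in $L^2$ of the coupling,
\begin{equation}\label{eq:couple}
\big(\sqrt{\E_S[f\rho]}-\sqrt{\E_{S'}[f\rho']}\big)^2\leq\frac2{\tau j}\,\E_S\sum_{s=(v,a,x,b)}(\nabla_s\sqrt f)^2 .
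\end{equation}

We now remove the densities. Let $\varphi:=\E[f\mid N(v),N(a),N(b)]^{1/2}$ and $y:=\sqrt{g(S)}$. Then $\E_S[f\rho]-y^2=\E_S[(\rho-1)(\varphi-y)(\varphi+y)]$ and $\E_S(\varphi+y)^2\leq4y^2$. By the Cauchy--Schwarz inequality, \eqref{eq:rho} and \eqref{eq:psi},
\begin{align*}
\big(\sqrt{\E_S[f\rho]}-y\big)^2&\leq4\,\E_S\big[(\rho-1)^2(\varphi-y)^2\big]\\
&\leq Cj^{-4/3}\,\Ent_S(\varphi^2)+C\,\E_S\big[f(j^{-5/6}\one_\B+\one_{\B_0})\big]+Ce^{-c\sqrt j}g(S).
\end{align*}
The same bound holds for $S'$ and $\rho'$, and $\mu(S)\leq C\mu(S')$.

Insert these estimates and \eqref{eq:couple} into Lemma~\ref{lem:rowLSI}, and average over $v$. For given $a,b$, only the vertices $v$ adjacent to exactly one of them contribute. On $\B_0$ there are at most $2\xi+|d_a-d_b|\leq3\tau j$ such vertices. We obtain
$$
\bar\Delta_1\leq\frac C{\tau j^3}\D(f)+\frac C{j^2}\sum_{a,b}\Big(j^{-4/3}\sum_v\Delta_{\{v,a,b\}}+j^{1/6}\,\E[f\one_\B]+\tau j\,\E[f\one_{\B_0}]+je^{-c\sqrt j}\,\E f\Big).
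$$
The events $\B$ and $\B_0$ are determined by $N(a)$ and $N(b)$. The variational formula for entropy gives $t\,\E[f\one_\B]\leq\Delta_{\{a,b\}}+e^t\,\Prob(\B)\,\E f$ for $t>0$, and likewise for $\B_0$. Hence
$$
\E[f\one_\B]\leq Cj^{-1/2}\Delta_{\{a,b\}}+e^{-c\sqrt j}\,\E f,\qquad \E[f\one_{\B_0}]\leq Cj^{-1}\Delta_{\{a,b\}}+e^{-cj}\,\E f .
$$
Since $\Delta_{\{a,b\}}\leq\Delta_{\{v,a,b\}}$ for every $v$, the entropy terms add up to at most $C(j^{-1/3}+\tau)\bar\Delta_3$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dense}}
Order $V$ uniformly at random, independently of $G\sim\pi$, and let $U_j$ consist of the last $j$ vertices. Let $\mathcal F_j$ be generated by $U_j$ and by the edges of $G$ not contained in $U_j$. Given $\mathcal F_j$, the graph $G[U_j]$ is uniform among the graphs with its degree sequence. With $h_j:=\E\,\Ent(f\mid\mathcal F_j)$, the chain rule gives $h_j-h_{j-i}=\E\bar\Delta_i$, where $\bar\Delta_i$ is computed conditionally on $\mathcal F_j$.

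Given $G$, the degree sequence of $G[U_j]$ fails to be balanced with probability at most $Cj\exp(-cj^{2\sigma})$, by Hoeffding's inequality for sampling without replacement. A given switching lies within $U_j$ with probability at most $(j/n)^4$. By Lemmas~\ref{lem:rare} and~\ref{lem:vertex}, for $j>j_0$ with $j_0$ large,
$$
h_j-h_{j-1}\leq\frac{Cj}{\tau n^4}\D(f)+C\tau(h_j-h_{j-3})+e^{-j^{1/3}}\,\E f+Cje^{-cj^{2\sigma}}\,\Ent f .
$$
The differences $h_j-h_{j-3}$ sum to at most $3\,\Ent f$. There are finitely many degree sequences on $j_0$ vertices, and the switch chain is irreducible for each. Hence $h_{j_0}\leq C(j_0)n^{-4}\D(f)$, and the case $|V|\leq j_0$ is covered as well. Choosing $\tau$ small and then $j_0$ large, and summing over $j$, we get for every real function $\varphi$
\begin{equation}\label{eq:defect}
\Ent(\varphi^2)\leq Cn^{-2}\,\E\Gamma(\varphi)+\tfrac12\E\varphi^2 .
\end{equation}

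It remains to remove the last term. If $\varphi$ has median zero, the support of each of $\varphi_\pm$ has measure at most $1/2$, so $\Ent(\varphi_\pm^2)\geq(\log2)\,\E\varphi_\pm^2$. Since $\log2>1/2$ and $\Gamma(\varphi_+)+\Gamma(\varphi_-)\leq\Gamma(\varphi)$, inequality \eqref{eq:defect} yields $\Var\,\varphi\leq Cn^{-2}\,\E\Gamma(\varphi)$. We conclude by applying \eqref{eq:defect} to $\varphi-\E\varphi$ and using Rothaus' inequality \cite{Rot},
$$
\Ent(\varphi^2)\leq\Ent\big((\varphi-\E\varphi)^2\big)+2\,\Var\,\varphi. \eqno\qed
$$

\section{Curvature of the switch chain}\label{sec:curv}

Let $P_t:=e^{tL}$, and let $\Gamma_2(g):=\frac12L\Gamma(g)-\frac12\sum_s\nabla_sg\,\nabla_sLg$ be the Bakry--\'Emery iterated form.

\subsection{Squares and hexagons}
Fix $G$ and a function $g$ with $g(G)=0$. Write $u_s:=g(G^s)$, so that $\Gamma(g)(G)=\frac12\|u\|^2$. Expanding the definition gives
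\begin{equation}\label{eq:G2}
\begin{split}
\Gamma_2(g)(G)={}&\frac14\sum_{s\in\Sw(G)}\ \sum_{s''\in\Sw(G^s)}\big(g(G\triangle s\triangle s'')-2u_s\big)^2-\frac12\sum_{\{s,s'\}\subset\Sw(G)}(u_s-u_{s'})^2\\
&+\frac14\sum_{s\in\Sw(G)}\big(|\Sw(G)|-|\Sw(G^s)|\big)u_s^2 .
\end{split}
\end{equation}
A family of $r$ two-step paths with a common endpoint and with first steps $s_1,\dots,s_r$ contributes at least $\frac1r\sum_{i<i'}(u_{s_i}-u_{s_{i'}})^2$ to the first sum. We use two kinds of families, which are pairwise disjoint.

Two edge-disjoint switchings commute. They give a family with $r=2$, which cancels their term in the second sum.

Next, let a {\it hexagon} be a $6$--cycle of $K$ whose edges lie alternately inside and outside $G$. Each of its three long diagonals splits it into two $4$--cycles, exactly one of which is a switching of $G$. We call that one a {\it half} of the hexagon. Performing it and then the other $4$--cycle flips the hexagon, so we get a family with $r=3$.

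Let $\hex(s,s')$ be the number of hexagons having both $s$ and $s'$ as halves. We have shown that
\begin{equation}\label{eq:hex}
\Gamma_2(g)(G)\geq\sum_{\{s,s'\}:\,s\cap s'\neq\emptyset}\Big(\frac{\hex(s,s')}3-\frac12\Big)(u_s-u_{s'})^2-\frac14\max_s\big||\Sw(G)|-|\Sw(G^s)|\big|\,\|u\|^2 .
\end{equation}
We need two estimates of $\hex$. Cycles are written as lists of vertices, and $A_{xy}:=\one_{\{xy\in G\}}$.
\begin{itemize}
\item[(a)] Let $s=(i,a,j,b)$ and $s'=(i,a,j',b')$ span six vertices, with $ia\in G$. If $j'b\notin G$, then $(i,a,j,b,j',b')$ is a hexagon with halves $s$ and $s'$. If $jb'\notin G$, so is $(i,a,j',b',j,b)$. Hence $\hex(s,s')\geq2-A_{j'b}-A_{jb'}$. When $ia\notin G$, complementation gives $\hex(s,s')\geq A_{j'b}+A_{jb'}$.
\item[(b)] Let $s=(i,a,j,b)$ and $s'=(i,a,j,b')$, labeled so that $ia\in G$. For every further vertex $l\in N(b')\setminus N(b)$, the cycle $(i,a,j,b,l,b')$ is a hexagon with halves $s$ and $s'$. By symmetry, $\hex(s,s')\geq|N(b)\triangle N(b')|-5$.
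\end{itemize}

\begin{prop}\label{prop:curv1}
For every degree sequence, $\Gamma_2(g)\geq-C\Lambda\,\Gamma(g)$ at every $G\in\Omega$.
\end{prop}
\begin{proof}
Fix $s\in\Sw(G)$. Call an edge of $G$ {\it close} if it meets $N[x]$ for some vertex $x$ of $s$. There are at most $4\Lambda$ close edges. At most $2\Lambda$ switchings create one of the two edges created by $s$. Any other switching meeting $s$ removes an edge $e\in s\cap G$ and a second edge $e'$. If $e'$ is not close, then all $\kappa$ ways of re-pairing $e$ and $e'$ are switchings $s'$, and $\hex(s,s')\geq2$ by (a).

Thus $2\kappa m+O(\Lambda)$ switchings meet $s$, and all but $O(\Lambda)$ of them have a positive coefficient in \eqref{eq:hex}. The same count holds in $G^s$, while the switchings disjoint from $s$ are common to $G$ and $G^s$. Hence $|\Sw(G)|-|\Sw(G^s)|=O(\Lambda)$, and \eqref{eq:hex} gives the result.
\end{proof}

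\subsection{Dense quasirandom graphs}
For the rest of the section we are in the setting of Section~\ref{sec:dense}. We put $\lambda:=n^2pq$. Let $B$ be the $n\times n$ matrix with entries $A_{xy}-p$, with rows and columns indexed by the two sides if $\kappa=1$, and by $V$ if $\kappa=2$. For distinct $x,y$, on the same side if $\kappa=1$, set
$$
M_{xy}:=|N(x)\cap N(y)|-p^2n.
$$
Call $G$ {\it $\eta$--quasirandom} if $|M_{xy}|\leq\eta n$ for all such pairs. The off-diagonal entries of $BB^\top$ are the $M_{xy}$, so such a graph satisfies $\|B\|_{op}^2\leq\eta n^2+n$.

\begin{prop}\label{prop:curv2}
If $\eta$ is small, $n\geq1/\eta$ and $G$ is $\eta$--quasirandom, then $\Gamma_2(g)\geq-C\sqrt\eta\,n^2\,\Gamma(g)$ at $G$.
\end{prop}
\begin{proof}
We call an error {\it negligible} if it is $O(\sqrt\eta\,n^2)\|u\|^2$. Let $\gamma$ denote a path in $K$ made of one edge of $G$ and one edge of $K\setminus G$, and let $e$ denote an edge of $K$. Let $\Sw_\gamma$ and $\Sw_e$ be the sets of switchings containing $\gamma$ and $e$. Let $\V_\gamma$ and $\V_e$ be the sums of squared deviations of $u$ from its mean over these sets. Quasirandomness gives
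$$
|\Sw_\gamma|=npq+O(\eta n),\qquad |\Sw_e|=\begin{cases}q\lambda+O(\eta n^2),&e\in G,\\ p\lambda+O(\eta n^2),&e\notin G.\end{cases}
$$
For a given $s$, only $O(n)$ switchings $s'$ meet $s$ and span at most five vertices with it. Changing the coefficients of all such pairs by $O(1)$ is negligible. It also follows that $2\lambda+O(\eta n^2)$ switchings meet $s$, both in $G$ and in $G^s$. So the last term of \eqref{eq:hex} is negligible.

By (b), two switchings in $\Sw_\gamma$ have $\hex\geq2npq-O(\eta n)$. The sum of $(u_s-u_{s'})^2$ over the pairs in $\Sw_\gamma$ equals $|\Sw_\gamma|\V_\gamma$. Up to a negligible error, the pairs of type (b) therefore contribute at least
\begin{equation}\label{eq:typeb}
\tfrac23pq\,\lambda\sum_\gamma\V_\gamma .
\end{equation}

Now let $e=ia\in G$, and put $I:=\{j:ja\in K\setminus G\}$ and $J:=\{b:ib\in K\setminus G\}$. The set $\Sw_e$ is identified with the set of pairs $(j,b)\in I\times J$ with $A_{jb}=1$. We have $|I|,|J|=qn+O(1)$, and all row and column sums of $A_{I\times J}$ are $npq+O(\eta n)$. By (a), the coefficient of $(u_{jb}-u_{j'b'})^2$ is at least $\frac16-\frac23p-\frac13(B_{jb'}+B_{j'b})$. The terms with $B$ are controlled by
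$$
\sum_{(j,b),(j',b')\in\Sw_e}B_{jb'}(u_{jb}-u_{j'b'})^2=O(\sqrt\eta\,n^2)\sum_{s\in\Sw_e}u_s^2 .
$$
To see this, expand the square. The coefficient of $u_{jb}^2$ is $\sum_{b'\in J}B_{jb'}(npq+O(\eta n))=O(\eta n^2)$, and similarly for $u_{j'b'}^2$. The cross term is the bilinear form of $B$ evaluated at the row sums and the column sums of $u$, so it is at most $2\|B\|_{op}\,n\sum_{s\in\Sw_e}u_s^2$ in absolute value.

The same computation applies to $e\notin G$, with $p$ and $q$ exchanged. Up to a negligible error, the pairs of type (a) thus contribute at least
\begin{equation}\label{eq:typea}
\lambda\sum_{e\in G}\Big(\frac q6-\frac23pq\Big)\V_e+\lambda\sum_{e\in K\setminus G}\Big(\frac p6-\frac23pq\Big)\V_e .
\end{equation}

To compare the two contributions, take $(j,b)$ uniform in $\Sw_e$. The maximal correlation $\varrho$ of $j$ and $b$ is the second singular value of $A_{I\times J}$ normalized by its row and column sums. Since $A_{I\times J}$ differs from $B_{I\times J}$ by a matrix of rank one, $\varrho=O(\sqrt\eta)$. On centered functions, the sum of the two conditional expectation operators has norm at most $1+\varrho$. Hence $(1-\varrho)\Var\,u\leq\E\Var(u\mid j)+\E\Var(u\mid b)$. Fixing $j$ or $b$ amounts to fixing a path $\gamma\ni e$, so
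$$
\V_e\leq\big(1+O(\sqrt\eta)\big)\sum_{\gamma\ni e}\V_\gamma .
$$
The same holds for $e\notin G$. Each $\gamma$ contains one edge of each kind. Up to a negligible error, the sum of \eqref{eq:typeb} and \eqref{eq:typea} is therefore at least
$$
\lambda\Big[\frac23pq-\Big(\frac23pq-\frac q6\Big)_+-\Big(\frac23pq-\frac p6\Big)_+\Big]\sum_\gamma\V_\gamma .
$$
The bracket is clearly non-negative if one of the positive parts vanishes. Otherwise it equals $(1-4pq)/6\geq0$.
\end{proof}

The chain reaches quasirandom graphs within a bounded number of relaxation times. We write $\nu_t:=P_t(G_0,\cdot)$ and $f_t:=\nu_t/\pi$.

\begin{lemma}\label{lem:burn}
For every $\eta>0$ there is $C_\eta$ such that for all large $n$, all $G_0$ and all $t\geq C_\eta/n^2$,
$$
\nu_t(G\mbox{ is not $\eta$--quasirandom})\leq\exp(-n^{1/3}).
$$
\end{lemma}
\begin{proof}
Let $\|B\|_\square:=\max_{I,J}|\sum_{I\times J}B_{xy}|$, and let $\eta'$ be a small multiple of $\eta$. For fixed $I,J$, the sum has mean $O(n)$ under $\pi$ by symmetry, and its $\Gamma$ is $O(n^4)$. Proposition~\ref{prop:dense} implies an MLSI. The Herbst argument and a union bound then give $\pi(\|B\|_\square>\eta'n^2)\leq e^{-c_\eta n^2}$.

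Proposition~\ref{prop:dense} also gives hypercontractivity \cite{DSC}: $\|f_t\|_2\leq\|f_0\|_{1+\exp(-cn^2t)}$. Hence $\log\|f_t\|_2\leq n^2e^{-cn^2t}$. By the Cauchy--Schwarz inequality, there is $t_0=O_\eta(n^{-2})$ such that
\begin{equation}\label{eq:cut}
\nu_t(\|B\|_\square>\eta'n^2)\leq e^{-c_\eta n^2/4},\qquad t\geq t_0 .
\end{equation}

Fix $M=M_{xy}$. It is changed by $O(n^3)$ switchings, each time by at most two, and $O(n^2)$ switchings contain both $x$ and $y$. Up to $O(n^2)$, the contribution to $LM$ of the switchings through $x$ is
$$
\sum_{a,b,l}A_{xa}(1-A_{xb})A_{lb}(1-A_{la})(A_{yb}-A_{ya}).
$$
Replacing $A_{lb}$ by $p$ and $1-A_{la}$ by $q$ costs $O(n\|B\|_\square)$. It leaves $npq\,(d^2-n|N(x)\cap N(y)|)=-\lambda M$. Thus $LM=-2\lambda M+O(n\|B\|_\square+n^2)$. For $\psi:=\exp(\pm M/\sqrt n)$ this gives
$$
L\psi\leq\psi\big(-2\lambda\log\psi+C\sqrt n\,\|B\|_\square+Cn^2\big).
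$$
If $\|B\|_\square\leq\eta'n^2$ and $\log\psi\geq\eta\sqrt n/2$, then $L\psi\leq-c\eta n^{5/2}\psi$. In all cases $|\log\psi|\leq\sqrt n$ and $L\psi\leq Cn^{5/2}\psi$. Together with \eqref{eq:cut}, for $t\geq t_0$ and large $n$,
$$
\frac d{dt}\nu_t(\psi)\leq-c\eta n^{5/2}\nu_t(\psi)+Cn^{5/2}e^{\eta\sqrt n/2}.
$$
Hence $\nu_t(\psi)\leq C\eta^{-1}e^{\eta\sqrt n/2}$ for $t\geq t_0+C/(\eta n^2)$. Markov's inequality and a union bound over $x,y$ and the sign finish the proof.
\end{proof}

\section{Mixing of the switch chain}\label{sec:mixing}

We work with $L$. Passing to $Q$ multiplies all times and constants by $\kappa\binom m2\asymp m^2$. As above, $\nu_t$ is the law at time $t$ of the chain started at $G_0$, and $f_t$ is its density. Note that $\log|\Omega|\leq2m\log(2m)$.

We recall the interpolation argument of Bakry and \'Emery. For $0\leq r\leq t$, let $\psi(r):=\nu_r(\Gamma(P_{t-r}g))$. Then
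\begin{equation}\label{eq:interp}
\Var_{\nu_t}g=2\int_0^t\psi(r)\,dr,\qquad \psi'(r)=2\nu_r\big(\Gamma_2(P_{t-r}g)\big).
\end{equation}
By Proposition~\ref{prop:curv1}, $\psi'\geq-C\Lambda\psi$, and so
\begin{equation}\label{eq:LP}
\Var_{\nu_t}g\leq2te^{C\Lambda t}\,\nu_t(\Gamma(g)).
\end{equation}

\subsection{Proof of Theorems~\ref{th:regular} and~\ref{th:general}}
In the regular case, $d\leq c_0n/2$ implies $\Lambda\leq c_0m$. The upper bounds therefore follow from Proposition~\ref{prop:sparse}, from Proposition~\ref{prop:dense} with $p_0=c_0/2$, and from \eqref{eq:mix}.

For the lower bounds, let $\one_e$ be the indicator of $\{e\in G\}$. We have $\E\one_e\leq2/3$ for every $e$. In the regular case this holds by symmetry. When $\Lambda\leq c_0m$, it follows from Lemma~\ref{lem:marg}, since the empty set is thin. Hence
$$
\sum_e\Var\,\one_e\geq m/3,\qquad \sum_e\E\Gamma(\one_e)=2\,\E|\Sw(G)|\leq2m^2 ,
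$$
so that $2\alpha_{MLSI}(L)\geq\trel(L)\geq1/(6m)$. Moreover $\E\Gamma(\one_e)\leq2m\,\E\one_e$. Testing the LSI on $\one_e$ gives $\alpha_{LSI}(L)\geq\log(1/\E\one_e)/(2m)$, which is of order $\log(n/d)/m$ in the regular case.

By the spectral theorem and Jensen's inequality, $\sum_e\Cov(\one_e,P_t\one_e)\geq\frac m3e^{-6mt}$. The left side is the average over $G_0\sim\pi$ of $\nu_t(Z)-\E Z$, where $Z(G):=|G\cap G_0|$. So there is $G_0$ with $\nu_t(Z)-\E Z\geq\frac m3e^{-6mt}$. As $\Gamma(Z)\leq2m^2$ and $\Lambda\leq m$, the Poincar\'e inequality and \eqref{eq:LP} give
$$
\Var_\pi Z\leq Cm,\qquad \Var_{\nu_t}Z\leq4m^2te^{Cmt}.
$$
For $t=c\log m/m$ with $c$ small, Chebyshev's inequality yields $\|\nu_t-\pi\|_{TV}\to1$ as $m\to\infty$. For bounded $m$, the lower bound on $\tmix$ follows from the one on $\trel$. \qed

\subsection{Proof of Theorem~\ref{th:cutoff}}
By passing to subsequences, we may assume that either $\Lambda=o(m)$, or we are in the regular case with $d/n\geq p_0>0$. Let $H(t):=\Ent f_t$, so that $H'(t)=-\I(f_t)$. By the MLSI, there is a universal $C_1$ such that $H(T)\leq1$ at $T:=C_1\log m/m$.

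Fix $\zeta>0$. We claim that for large $m$, all $G_0$, all $g$ and all $t\leq T$,
\begin{equation}\label{eq:LP2}
\Var_{\nu_t}g\leq m^{\zeta-1}\,\nu_t(\Gamma(g))+m^{-4}\|g\|_\infty^2 .
\end{equation}
If $\Lambda=o(m)$, this follows from \eqref{eq:LP}. In the dense case we use \eqref{eq:interp}. For $r\leq C_\eta/n^2$ we have $\psi'\geq-Cm\psi$. For larger $r$, Propositions~\ref{prop:curv1} and~\ref{prop:curv2} and Lemma~\ref{lem:burn} give
$$
\psi'\geq-C\sqrt\eta\,m\,\psi-Cm^3e^{-n^{1/3}}\|g\|_\infty^2 .
$$
Gr\"onwall's lemma, with $\eta$ small in terms of $\zeta$ and $p_0$, proves \eqref{eq:LP2}.

The rest of the argument follows \cite{Sal,PS}. Let $t\in[1/m,T]$, $\phi_t:=1+f_t$ and $g:=\log\phi_t$. The matrix $L+m^2$ has non-negative entries, so $e^{m^2t}\phi_t(G)=\sum_ic_it^i$ with $c_i\geq0$. Apply Jensen's inequality to the function $i\mapsto2^i$ with weights proportional to $c_it^i$. For any $s\in\Sw(G)$, we get
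$$
\frac{\phi_t(G^s)}{\phi_t(G)}\leq\frac{(L+m^2)\phi_t(G)}{\phi_t(G)}\leq\frac1t\log_2\frac{e^{m^2t}\phi_{2t}(G)}{\phi_t(G)}\leq\frac1t\log_2\big(2|\Omega|e^{m^2t}\big)\leq Cm^3 .
$$
Since $(x+y)\log^2(x/y)\leq(2+|\log(x/y)|)\Phi(x,y)$, it follows that
$$
\nu_t(\Gamma(g))\leq\E[\phi_t\Gamma(g)]\leq C\log m\ \I(\phi_t)\leq C\log m\ \I(f_t).
$$
Also $0\leq g\leq m^2$. Thus \eqref{eq:LP2} gives
\begin{equation}\label{eq:varent}
\Var_{\nu_t}g\leq Cm^{\zeta-1}\log m\ |H'(t)|+1 .
\end{equation}

Let $t_*=t_*(G_0)\leq T$ be the first time at which $H\leq m^{2\zeta}$, and suppose that $t_*\geq2/m$. The integral of $|H'|/H^2$ over $[t_*-1/m,t_*]$ is at most $m^{-2\zeta}$. So some $t$ in this interval has $|H'(t)|\leq m^{1-2\zeta}H(t)^2$, and \eqref{eq:varent} yields $\Var_{\nu_t}g=o(H(t)^2)$. As $\nu_t(g)\geq H(t)$, we get $\nu_t(g\geq H(t)/2)=1-o(1)$. On the other hand, $\pi(g\geq H(t)/2)\leq2e^{-H(t)/2}=o(1)$. Hence $\|\nu_t-\pi\|_{TV}=1-o(1)$.

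By the MLSI and Pinsker's inequality, the distance to stationarity is $o(1)$ at time $t_*+C\zeta\log m/m$. With $t^*:=\max_{G_0}t_*(G_0)$, we conclude that for every fixed $\varepsilon\in(0,1)$ and all large $m$,
$$
t^*-\frac2m\leq\tmix(L,\varepsilon)\leq t^*+\frac{C\zeta\log m}m .
$$
Since $\tmix(L,1/4)\geq c\log m/m$ and $\zeta$ is arbitrary, the theorem follows. \qed

\subsection{The cutoff time for small degrees}
Here we do use the relation with random transpositions that underlies \cite{TY1,TY2}.

\begin{prop}\label{prop:location}
Let $K$ be complete bipartite and $\Lambda\leq\sqrt m$. For every $\varepsilon\in(0,1)$ and all $m\geq m(\varepsilon)$,
$$
\Big|\tmix(Q,\varepsilon)-\frac12m\log m\Big|\leq Cm\log(\Lambda\log m).
$$
In particular, $\tmix(Q,\varepsilon)=(\frac12+o(1))\,nd\log n$ for regular bipartite graphs with $d=n^{o(1)}$.
\end{prop}
\begin{proof}
Lift graphs to bijections between the $m$ left and the $m$ right half-edges. Every graph in $\Omega$ has the same number of lifts. Let each pair of left half-edges ring at rate one, and exchange their partners if the result is simple. This process projects to the chain generated by $L$.

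At $t=m^{-1}\log(m/(\Lambda\log m))$, the number of left half-edges which have not rung has mean $\mu=me^{-(m-1)t}\geq\Lambda\log m$ and variance at most $\mu+\mu^2(e^t-1)$. So $|G\cap G_0|\geq\frac12\Lambda\log m$ with $\nu_t$--probability $1-o(1)$. Under $\pi$, this overlap has mean at most $4\Lambda$ by Lemma~\ref{lem:marg}. The lower bound follows.

For the upper bound, let $t=(\log m+2)/m$. Let $\nu$ and $\tilde\nu$ be the laws at time $t$ of the lifted process and of the process in which all exchanges are performed. At most $m\Lambda$ exchanges are blocked in any simple state. Comparing the likelihoods of trajectories gives $\nu\leq e^{m\Lambda t}\tilde\nu$.

The measure $\tilde\nu$ is the law of the random transposition shuffle, in which two positions are chosen independently at each step, after a Poisson number of steps with mean $\frac m2(\log m+2)$. By Diaconis and Shahshahani \cite{DS}, the density of this shuffle has $L^2$ norm at most $C$ after $\frac m2(\log m+1)$ or more steps. Thus $\tilde\nu=\tilde\nu'+\tilde\nu''$, where $\tilde\nu'$ has a density of $L^2$ norm at most $C$, and $\tilde\nu''$ has mass at most $e^{-cm/\log m}$.

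Since $m\Lambda t\leq C\sqrt m\log m$, the measure $\min(\nu,e^{m\Lambda t}\tilde\nu')$ has mass $1-o(1)$. Its density with respect to the uniform measure on simple lifts has $L^2$ norm at most $Ce^{m\Lambda t}$. Hence $\nu_t$ is within $o(1)$ in total variation of a probability measure with relative entropy at most $C\Lambda\log m$. By Proposition~\ref{prop:sparse} and Pinsker's inequality, a further time $Cm^{-1}\log(\Lambda\log m)$ brings the distance to $\pi$ down to $o(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} S.~Bobkov, P.~Tetali, Modified logarithmic Sobolev inequalities in discrete settings, J. Theoret. Probab. 19 (2006).

\bibitem{CGM} E.~R.~Canfield, C.~Greenhill, B.~D.~McKay, Asymptotic enumeration of dense 0-1 matrices with specified line sums, J. Combin. Theory Ser. A 115 (2008).

\bibitem{CSC} G.-Y.~Chen, L.~Saloff-Coste, Comparison of cutoffs between lazy walks and Markovian semigroups, J. Appl. Probab. 50 (2013).

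\bibitem{CFYZ} X.~Chen, W.~Feng, Y.~Yin, X.~Zhang, Rapid mixing of Glauber dynamics via spectral independence for all degrees, FOCS 2021.

\bibitem{CDG} C.~Cooper, M.~Dyer, C.~Greenhill, Sampling regular graphs and a peer-to-peer network, Combin. Probab. Comput. 16 (2007).

\bibitem{CGMo} M.~Cryan, H.~Guo, G.~Mousa, Modified log-Sobolev inequalities for strongly log-concave distributions, Ann. Probab. 49 (2021).

\bibitem{DSC} P.~Diaconis, L.~Saloff-Coste, Logarithmic Sobolev inequalities for finite Markov chains, Ann. Appl. Probab. 6 (1996).

\bibitem{DS} P.~Diaconis, M.~Shahshahani, Generating a random permutation with random transpositions, Z. Wahrsch. Verw. Gebiete 57 (1981).

\bibitem{FQW} W.~Fu, Q.~Qin, G.~Wang, Spectral gap for the binary fixed-margin swap chain, arXiv:2606.22636.

\bibitem{GQ} F.~Gao, J.~Quastel, Exponential decay of entropy in the random transposition and Bernoulli--Laplace models, Ann. Appl. Probab. 13 (2003).

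\bibitem{Goel} S.~Goel, Modified logarithmic Sobolev inequalities for some models of random walk, Stochastic Process. Appl. 114 (2004).

\bibitem{GS} C.~Greenhill, M.~Sfragara, The switch Markov chain for sampling irregular graphs and digraphs, Theoret. Comput. Sci. 719 (2018).

\bibitem{JP} K.~Joag-Dev, F.~Proschan, Negative association of random variables with applications, Ann. Statist. 11 (1983).

\bibitem{KTV} R.~Kannan, P.~Tetali, S.~Vempala, Simple Markov-chain algorithms for generating bipartite graphs and tournaments, Random Structures Algorithms 14 (1999).

\bibitem{KBM} A.~Kortchemski, A.~Bu\v{s}i\'c, L.~Massouli\'e, Macroscopic cutoff for a constrained switch chain, arXiv:2612.19353.

\bibitem{LY} T.-Y.~Lee, H.-T.~Yau, Logarithmic Sobolev inequality for some models of random walks, Ann. Probab. 26 (1998).

\bibitem{LuY} S.~L.~Lu, H.-T.~Yau, Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics, Comm. Math. Phys. 156 (1993).

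\bibitem{McK} B.~D.~McKay, Subgraphs of random graphs with specified degrees, Congr. Numer. 33 (1981).

\bibitem{MW} B.~D.~McKay, N.~C.~Wormald, Asymptotic enumeration by degree sequence of graphs of high degree, European J. Combin. 11 (1990).

\bibitem{OAI} OpenAI, Polynomial mixing of the switch chain for every graphical degree sequence, preprint (2026), github.com/openai/math.

\bibitem{Ped} F.~Pedrotti, Entropy-Wasserstein regularization, defective local concentration and a cutoff criterion beyond non-negative curvature, arXiv:2601.13259.

\bibitem{PS} F.~Pedrotti, J.~Salez, A new cutoff criterion for non-negatively curved chains, arXiv:2501.13079.

\bibitem{Rob} S.~J.~Robertson, Mixing times of switch chains via high-dimensional expansion, arXiv:2610.09506.

\bibitem{Rot} O.~Rothaus, Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities, J. Funct. Anal. 64 (1985).

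\bibitem{Sal} J.~Salez, Cutoff for non-negatively curved Markov chains, J. Eur. Math. Soc. 26 (2024).

\bibitem{STY} J.~Salez, K.~Tikhomirov, P.~Youssef, Upgrading MLSI to LSI for reversible Markov chains, arXiv:2212.06028.

\bibitem{SY} J.~Salez, P.~Youssef, Intrinsic regularity in the discrete log-Sobolev inequality, arXiv:2503.02793.

\bibitem{TY1} K.~Tikhomirov, P.~Youssef, Sharp Poincar\'e and log-Sobolev inequalities for the switch chain on regular bipartite graphs, arXiv:2007.02729.

\bibitem{TY2} K.~Tikhomirov, P.~Youssef, Regularized modified log-Sobolev inequalities, and comparison of Markov chains, arXiv:2206.12477.

\end{thebibliography}

\end{document}
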